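\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bg}{{\mathbf g}}

\title[A spectral gap for random polynomial permutations]{A spectral gap theorem for random polynomial permutations modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the almost-everywhere spectral gap problem for polynomial permutations of $(\bZ/p^k\bZ)^d$, where $d\ge2$: two random permutations act with a gap that does not depend on $k$. The proof uses $p$-adic interpolation of functions and of orbits.
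\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The basic result on expansion modulo the powers of a prime is the following (see \cite{BGp}, and \cite{SG} for other semisimple groups).

\begin{theorem}[Bourgain--Gamburd]
\label{T:BG}
Let $S\subset\mathrm{SL}_2(\bZ)$ be a finite set generating a Zariski dense subgroup, and let $p$ be a sufficiently large prime. Then the Cayley graphs of $\mathrm{SL}_2(\bZ/p^k\bZ)$ with respect to $S$, for $k\ge1$, form a family of expanders.
\end{theorem}

The proof needs the entries of the generators to be algebraic, so it says nothing about generators drawn at random from $\mathrm{SL}_2(\bZ_p)$. The \emph{almost-everywhere spectral gap problem} for an action of a compact group asks whether Haar-almost every tuple of elements acts with a spectral gap. For $\mathrm{SU}(2)$ it was studied by Gamburd, Jakobson and Sarnak \cite{GJS}. In that case a gap is known for dense subgroups with algebraic generators \cite{BGsu}, and there are a zero-one law \cite{Fisher} and a weak Diophantine property for almost all generators \cite{KR}. For arbitrary topological generators, the bounds of Varj\'u \cite{Varju} for semisimple Lie groups and of Bradford \cite{Bradford} for various pro-$p$ groups deteriorate with the scale. Random generators do give expanders in finite simple groups of Lie type of bounded rank \cite{BGGT}.

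Much less is known for nonlinear actions. Bourgain, Gamburd and Sarnak conjectured expansion for the action of the Vieta involutions on the Markoff surface modulo primes (see \cite{BGS}). Caprace and Kassabov \cite{CK} obtained expanders from particular groups of polynomial automorphisms with property (T).

We solve the almost-everywhere problem for the action on $\bZ_p^d$ of the compact group of all polynomial permutations, that is, the inverse limit of the groups of permutations of $(\bZ/p^k\bZ)^d$ given by polynomials. Theorem~\ref{main} holds for every prime $p$, every $d\ge2$ and every number $m\ge2$ of generators. We know of no earlier bound for this model that is uniform in $k$. Our argument needs polynomials of unbounded degree. It does not settle the problem for $\mathrm{SL}_2(\bZ_p)$ or $\mathrm{SU}(2)$, nor the Markoff conjecture, and it does not cover $d=1$.

The closest earlier work concerns random coverings of graphs. Bilu and Linial \cite{BL}, and later Mohanty, O'Donnell and Paredes \cite{MOP}, built expanders from successive double covers whose signs are independent, or nearly independent on all sets of polylogarithmic size. Our graphs also form a tower of coverings. However, the graph at level $k$ has $p^{dk}$ vertices, while a polynomial map modulo $p^k$ is described by only $O(k^{d+1})$ digits, and the random signs that we use are not even pairwise independent.

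Here is an outline of the proof. By interpolation, the last digit of a polynomial map modulo $p^k$ can be changed by an arbitrary function of $x \bmod p^j$, where $p^j$ is about $k$. A trace computation then bounds the new eigenvalues at level $k$ in terms of a fully random twist of the graph at level $j$. That graph has about $k^d$ vertices. Since $d\ge2$, large deviations for the twist are rare enough to absorb the factor $p^{dk}$ in the trace. A truncation argument shows that the twisted graph has a gap almost as large as the expansion of small sets at level $j$, unless it already exceeds a fixed constant. So passing from level $\log k$ to level $k$ costs only a factor close to $1$, and the product of these factors converges. To start the recursion we need all orbits to have dimension at least two. We obtain this by placing orbits on $p$-adic analytic arcs, as in Skolem's method and its dynamical versions \cite{Bell,BGT,Poonen,CX}.

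Section~\ref{notation} contains the notation and the statement of Theorem~\ref{main}, which is proved in Section~\ref{proofs}. Section~\ref{further} treats connectedness and the rings $\bF_q[t]/(t^k)$.

\section{Notation and statement of the main result}
\label{notation}

Fix a prime $p$ and integers $d\ge2$ and $m\ge2$. Put $X=\bZ_p^d$, $X_k=(\bZ/p^k\bZ)^d$ and $V=\bF_p^d$. Finite sets and compact groups carry their uniform probability measures, and $L^2$-norms are taken with respect to these measures.

\subsection{Polynomial permutations}
Let $R$ be the closure of $\bZ_p[x_1,\dots,x_d]^d$ in the space of continuous maps $X\to X$. It is a compact additive group. On each ball $a+pX$, an element $g\in R$ is given by power series in $x-a$ with coefficients in $\bZ_p$, because the space of such series is compact. For $k\ge2$, Taylor's formula gives
\begin{equation}
\label{taylor}
g(x+p^{k-1}w)\equiv g(x)+p^{k-1}Dg(x)w \pmod{p^k}.
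\end{equation}
The matrix $Dg(x)\bmod p$ depends only on $x\bmod p$ and on the map induced by $g$ on $X_2$. By \eqref{taylor}, $g$ is bijective if and only if it permutes $X_2$.

Let $\cG$ be the set of bijective elements of $R$. It is the inverse limit of the groups $G_k$ $(k\ge2)$ of polynomial permutations of $X_k$. It is also an open subset of $R$. Its Haar measure is the normalized restriction of the additive Haar measure of $R$, since both measures project to the uniform measure on every $G_k$.

\subsection{Graphs and eigenvalues}
Let $\bg=(g_1,\dots,g_m)\in\cG^m$. The \emph{Schreier graph} $\cX_k$ has vertex set $X_k$ and one edge $(x,i)$ from $x$ to $g_ix$ for each $x$ and $i$. It is $2m$-regular, and reduction $\cX_k\to\cX_{k-1}$ is a covering. The Laplacian $\Delta$ on $L^2(X)$ is defined by
$$\langle\Delta f,f\rangle=\frac1{4m}\sum_{i=1}^m\|f\circ g_i-f\|^2 .$$
It satisfies $0\le\Delta\le1$ and preserves each subspace $L^2(X_k)$. The dimension of its kernel on $L^2(X_k)$ is the number of components of $\cX_k$.

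\begin{definition}
Let $H_k$ be the orthogonal complement of $L^2(X_{k-1})$ in $L^2(X_k)$. We write $\delta_k=\delta_k(\bg)$ for the least eigenvalue of $\Delta$ on $H_k$.
\end{definition}

We will count subgraphs as follows. Explore a connected subgraph with $v$ vertices from a root, and record at each vertex which of its $2m$ half-edges are present. This gives a binary string of length $2mv$, which together with the root determines the subgraph.

\subsection{Analytic flows}
Write $\bZ_p\langle\,\cdot\,\rangle$ for rings of power series whose coefficients tend to $0$. We use the following case of \cite[Theorem 1]{Poonen}.

\begin{fact}[Bell, Poonen]
\label{flow}
If $f\in\bZ_p\langle y_1,\dots,y_d\rangle^d$ and $f(y)\equiv y\pmod{p^2}$ coefficientwise, then there is $\Phi\in\bZ_p\langle y_1,\dots,y_d,s\rangle^d$ such that $\Phi(y,n)=f^n(y)$ for all integers $n\ge0$.
\end{fact}

We also need an estimate for sublevel sets.

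\begin{fact}
\label{sublevel}
For nonzero $f\in\bZ_p\langle y_1,\dots,y_d\rangle$ there are $C,\alpha>0$ such that $\{y\in X:|f(y)|\le\epsilon\}$ has measure at most $C\epsilon^\alpha$ for all $\epsilon>0$.
\end{fact}

Indeed, after a measure-preserving substitution $y_i\mapsto y_i+y_d^{e_i}$ $(i<d)$, Weierstrass preparation \cite[\S5.2]{BGR} writes $f$ as a function of constant absolute value times a polynomial that is monic in $y_d$. If a monic polynomial of degree $n\ge1$ has absolute value at most $\epsilon$ at a point, then that point is within $\epsilon^{1/n}$ of a root.

\subsection{The main result}

\begin{theorem}
\label{main}
For almost every $\bg\in\cG^m$ we have $\liminf_{k\to\infty}\delta_k(\bg)>0$. Equivalently, the graphs $\cX_k$ have a bounded number of components, and these components form a family of expanders.
\end{theorem}

Projecting to $G_k$ gives a finite form of the statement.

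\begin{cor}
For every $\epsilon>0$ there are $C,\delta>0$ with the following property. For every $k\ge2$, with probability at least $1-\epsilon$, the Schreier graph of $m$ independent uniform polynomial permutations of $(\bZ/p^k\bZ)^d$ has at most $C$ components and has no Laplace eigenvalue in $(0,\delta)$.
\end{cor}

\section{Proof of the main result}
\label{proofs}

For $k\ge dp$ put
$$j=j(k)=\lfloor\log_p(k/d)\rfloor,\qquad N=N(k)=|X_j|.$$
Then $1\le j\le k/2$ and $p^j>k/(dp)$, so that $N\ge k^2/(dp)^2$. Unless we say otherwise, constants depend only on $p$, $d$ and $m$.

We begin with the interpolation lemma that provides our random signs.

\begin{lemma}
\label{interpolation}
For every function $\varphi:X_j\to V$ there is $h_\varphi\in\bZ_p[x_1,\dots,x_d]^d$ such that $h_\varphi(x)\equiv p^{k-1}\varphi(x\bmod p^j)\pmod{p^k}$ for all $x\in X$.
\end{lemma}

\begin{proof}
By Lucas's theorem, the products $\prod_i\binom{x_i}{a_i}$ with $0\le a_i<p^j$ define functions $X_j\to\bF_p$. Their matrix of values is unitriangular, so they form a basis of the space of such functions. The denominator $\prod_i a_i!$ has valuation at most $\sum_i a_i\le k-1$.
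\end{proof}

Let $\varphi=(\varphi_1,\dots,\varphi_m)$ be a uniformly random tuple of functions $X_j\to V$, independent of $\bg$. Thus each edge $(x,i)$ of $\cX_j$ carries its own independent variable $\varphi_i(x)$. Put
$$\bg^\varphi=(g_1+h_{\varphi_1},\dots,g_m+h_{\varphi_m}).$$
This tuple has the same law as $\bg$, and it induces the same permutations of $X_{k-1}$ and hence of $X_2$. Therefore, to bound a probability or an expectation conditionally on $\cX_{k-1}$, it suffices to fix $\bg$ and prove the bound for $\bg^\varphi$. We call this \emph{resampling at level $k$}, and write $\bP_\varphi$ and $\bE_\varphi$ when only $\varphi$ is random.

Call a connected graph \emph{multicyclic} if it has more edges than vertices. Let $b(k)$ be the least number of vertices of a multicyclic subgraph of $\cX_k$; such subgraphs exist because $m\ge2$. An immersion of graphs is injective on fundamental groups, so the image of a multicyclic subgraph at a lower level is multicyclic. Hence $b$ is nondecreasing.

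\begin{lemma}
\label{girth}
Almost surely, for all large $k$,
$$b(3k)\ge\min\{\log_2k,\ b(j(k))+1\}.$$
In particular, $b(k)\to\infty$ almost surely.
\end{lemma}

\begin{proof}
For $k\le l\le3k$, let $Y_l$ count the multicyclic subgraphs of $\cX_l$ that have at most $\log_2k$ vertices, all distinct modulo $p^{j(k)}$. If the inequality fails, then $b(3k)=b(j(k))<\log_2 k$. A smallest multicyclic subgraph of $\cX_{3k}$ then maps injectively to $\cX_{j(k)}$, so $Y_{3k}\ge1$.

For $l>k$, a subgraph counted by $Y_l$ maps isomorphically onto one counted by $Y_{l-1}$. Fix the latter, with $v$ vertices and $e>v$ edges, and resample at level $l$. There are $p^{dv}$ ways to lift its vertices. Its edges have distinct images in $\cX_{j(l)}$, so a given lift of the vertices extends to all the edges with probability $p^{-de}$. Hence $\bE Y_l\le p^{-d}\,\bE Y_{l-1}$.

Our count of subgraphs gives $Y_k\le2k^{2m}p^{dk}$. So $\bE Y_{3k}\le2k^{2m}p^{-dk}$, and the Borel--Cantelli lemma applies.
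\end{proof}

Next we use analytic arcs to show that all orbits are large.

\begin{lemma}
\label{orbits}
For almost every $\bg$ there is $c(\bg)>0$ such that, for all $l$, every component of $\cX_l$ has at least $c(\bg)p^{2l}$ vertices.
\end{lemma}

\begin{proof}
For $i=1,2$ put $\psi_i=g_i^{|G_4|}$. This map induces the identity on $X_4$, so $D\psi_i\equiv I\pmod{p^2}$ by Taylor's formula. On each ball $a+p^2X$, in the coordinate $y=(x-a)/p^2$, it therefore satisfies the hypothesis of Fact~\ref{flow}. We obtain a flow $\psi_i^s$ $(s\in\bZ_p)$ and its vector field $\Theta_i(x)=\partial_s\psi_i^s(x)|_{s=0}$, which is analytic on each of these balls.

If $\Theta_i(x)=0$, then $\partial_s\psi_i^s(x)=D\psi_i^s(x)\Theta_i(x)=0$, and so $\psi_i(x)=x$. Conversely, if $x$ is periodic for $\psi_i$, then the series $\psi_i^s(x)-x$ has infinitely many zeros in $\bZ_p$. It then vanishes identically, so $\Theta_i(x)=0$.

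We record two properties that hold almost surely.

First, $\Theta_1$ and $\Theta_2$ have no common zero. At such a point, the $g_1$-cycle and the $g_2$-cycle would form a multicyclic subgraph of bounded size in every $\cX_l$, contrary to Lemma~\ref{girth}.

Second, $\Theta_i$ does not vanish identically on any of the balls. It suffices to see that a given point $a$ is almost surely not periodic for $g_i$. Suppose that its cycle in $X_{k-1}$ has length $v$ and embeds in $X_{j(k)}$. By resampling, $g_i^v(a)\equiv a\pmod{p^k}$ has conditional probability $p^{-d}$. For a point of period $v$, this event would have to occur for all large $k$.

Now fix $g_1$ with the second property. We claim that for almost every $g_2$, every $x$ with $\Theta_1(x)\ne0$ admits $n\ge0$ such that
\begin{equation}
\label{wedge}
\Theta_1(g_2z_n)\wedge Dg_2(z_n)\Theta_1(z_n)\ne0,\qquad\text{where } z_n=\psi_1^n(x).
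\end{equation}
By Fact~\ref{sublevel}, there is $\alpha\in(0,1]$ such that $\{|\Theta_1|\le\epsilon\}$ has measure $O(\epsilon^\alpha)$. Fix an integer $M>2d/\alpha$ and a number $r>0$, and let $x$ range over the compact set $K=\{|\Theta_1|\ge r\}$. The implied constants below may depend on $g_1$, $M$ and $r$.

Since $\psi_1$ is an isometry, $|\Theta_1(z_n)|\ge r$. The points $z_0,\dots,z_{M-1}$ are distinct, and by compactness their mutual distances are bounded below. By Hermite interpolation, the continuous additive map
$$R\longrightarrow\bZ_p^{M(d+d^2)},\qquad g\longmapsto\bigl(g(z_n),Dg(z_n)\bigr)_{n<M},$$
has image of bounded index. So the joint law of these values for $g=g_2$ has bounded density.

For a uniform point $y$ and an independent uniform matrix $A$, the inequality $|\Theta_1(y)\wedge A\Theta_1(z_n)|\le\epsilon$ has probability $O(\epsilon^{\alpha/2})$. Indeed, either $|\Theta_1(y)|\le\sqrt\epsilon$, or some coordinate of the wedge is a linear form in $A$ with a coefficient of absolute value at least $r\sqrt\epsilon$. Hence, for fixed $x\in K$, the first $M$ wedges in \eqref{wedge} are all $O(\epsilon)$ with probability $O(\epsilon^{M\alpha/2})$.

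These wedges are Lipschitz in $x$, uniformly in $g_2$, and $K$ has an $\epsilon$-net with $O(\epsilon^{-d})$ points. So the probability that they all vanish at some point of $K$ is $O(\epsilon^{M\alpha/2-d})$. Letting $\epsilon\to0$ and then $r\to0$ proves the claim. It also holds with the indices $1$ and $2$ exchanged.

Let $\bg$ have all these properties and let $x\in X$. We may assume that $\Theta_1(x)\ne0$. By \eqref{wedge}, the locally analytic map $(s,t)\mapsto\psi_1^sg_2\psi_1^t(x')$ has injective differential at some $(0,n)$ when $x'=x$. It is therefore bi-Lipschitz on a fixed neighborhood of $(0,n)$, uniformly for $x'$ near $x$. Its image lies in the closure of the orbit of $x'$. So that orbit has at least $cp^{2l}$ points modulo $p^l$, with $c>0$ uniform near $x$. The lemma follows from the compactness of $X$.
\end{proof}

We now compare level $k$ with level $j$. Let $\Xi$ be the set of nontrivial characters of $V$. For $l\ge1$, the maps $g_i$ act on $Z_l=X_l\times\Xi$ by
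$$g_i(x,\xi)=\bigl(g_ix,\ \xi\circ Dg_i(x)^{-1}\bigr).$$
Define unitary operators $T_i$ and a quadratic form $\cE$ on $L^2(Z_j)$ by
$$(T_if)(z)=\omega_i(z)f(g_iz),\qquad \omega_i(x,\xi)=\xi\bigl(Dg_i(x)^{-1}\varphi_i(x)\bigr),$$
$$\cE(f)=\frac1{4m}\sum_{i=1}^m\|T_if-f\|^2 .$$
Then $0\le\cE(f)\le\|f\|^2$. Let $\lambda(\varphi)$ be the least eigenvalue of $\cE$. The next lemma is an instance of the trace method (compare \cite{BS,BL}).

\begin{lemma}
\label{trace}
For every $\bg$ and every $n\ge1$,
$$\bE_\varphi\bigl(1-\delta_k(\bg^\varphi)\bigr)^n\le p^{dk}\,\bE_\varphi\bigl(1-\lambda(\varphi)\bigr)^n .$$
\end{lemma}

\begin{proof}
For $f\in H_k$, $x\in X_k$ and $\xi\in\Xi$, put
$$\widehat f(x,\xi)=p^{-d}\sum_{w\in V}f(x+p^{k-1}w)\overline{\xi(w)} .$$
Then $\widehat f(x+p^{k-1}w,\xi)=\xi(w)\widehat f(x,\xi)$. Choosing a lift to $X_k$ of each point of $X_{k-1}$ thus identifies $H_k$ with the space of functions on $Z_{k-1}$. By \eqref{taylor}, composition with $g_i+h_{\varphi_i}$ becomes the operator
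$$(U_if)(z)=c_i(z)\,\omega_i(z)\,f(g_iz).$$
Here $|c_i(z)|=1$, the function $c_i$ does not depend on $\varphi$, and $\omega_i$ is pulled back from $Z_j$.

The $n$-th power of $1-\Delta=\frac12+\frac1{4m}\sum_i(U_i+U_i^{-1})$ is a convex combination of products $U_\tau$, indexed by words $\tau$. Each has the form $(U_\tau f)(z)=c_\tau(z)\omega_\tau(z)f(\tau z)$, where only $\omega_\tau$ depends on $\varphi$. The corresponding product of the $T_i$ satisfies $T_\tau1=\omega_\tau$.

For fixed $z$, the map $\varphi\mapsto\omega_\tau(z)$ is a character of the additive group of all $\varphi$. Its mean is therefore $0$ or $1$, and so
$$\bigl|\bE_\varphi\operatorname{Tr}U_\tau\bigr|\le\sum_{z\in Z_{k-1}}\bE_\varphi\,\omega_\tau(z)=|Z_{k-1}|\;\bE_\varphi\langle T_\tau1,1\rangle .$$
Taking the convex combination gives $\bE_\varphi\operatorname{Tr}(1-\Delta)^n\le|Z_{k-1}|\,\bE_\varphi(1-\lambda(\varphi))^n$. The lemma follows because $1-\Delta\ge0$ and $|Z_{k-1}|\le p^{dk}$.
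\end{proof}

To estimate $\lambda(\varphi)$, let $\mu_p$ be the group of complex $p$-th roots of unity, and let $\Sigma$ be the finite set of nonzero functions $\Xi\to\{0\}\cup\mu_p$. Labels $\sigma\in\Sigma$ at $x$ and $\sigma'\in\Sigma$ at $g_ix$ are \emph{compatible} along the edge $(x,i)$ of $\cX_j$ if
$$\sigma(\xi)=\omega_i(x,\xi)\,\sigma'\bigl(\xi\circ Dg_i(x)^{-1}\bigr)\quad\text{for all }\xi\in\Xi .$$
A connected subgraph of $\cX_j$ is \emph{flat} if its vertices have labels that are compatible along all of its edges.

Given $\varphi$, either of two compatible labels determines the other. Given the two labels, they are compatible with probability at most $1/2$. Conditioning on the variables of a spanning tree, we find that a connected subgraph $H$ with $v$ vertices and $e$ edges satisfies
\begin{equation}
\label{flat}
\bP_\varphi(H\text{ is flat})\le|\Sigma|\,2^{-(e-v+1)} .
\end{equation}

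\begin{cor}
\label{positive}
For every $\bg$,
\begin{equation}
\label{split}
\bP_\varphi\bigl(\delta_k(\bg^\varphi)=0\bigr)\le p^{dk}|\Sigma|\sum_Y2^{-|Y|},
\end{equation}
where $Y$ runs over the vertex sets of the components of $\cX_j$. Almost surely, $\delta_k>0$ for all large $k$.
\end{cor}

\begin{proof}
Letting $n\to\infty$ in Lemma~\ref{trace} bounds the left side of \eqref{split} by $p^{dk}\bP_\varphi(\lambda(\varphi)=0)$. If $\lambda(\varphi)=0$, some nonzero function is fixed by all the $T_i$. Restrict it to an orbit in $Z_j$ on which it is nonzero, and rescale it to take values in $\mu_p$ there. This shows that a component of $\cX_j$ is flat. Now \eqref{flat} gives \eqref{split}.

By \eqref{split} and resampling, the event that $\delta_k=0$ while all components of $\cX_{j(k)}$ have at least $k^{3/2}$ vertices has summable probability. By Lemma~\ref{orbits}, the condition on the components holds almost surely for all large $k$.
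\end{proof}

The next lemma says that $\cE$ has a fixed gap away from a small set. Put
$$\eta_j=6\bigl(7|\Sigma|\,2^{-b(j)/4}+N^{-1/4}\bigr).$$

\begin{lemma}
\label{local gap}
There is a constant $c_0\in(0,1]$ such that, for every $\bg$, the following holds with $\bP_\varphi$-probability at least $1-\exp(-N^{3/4})$. There is a set $F\subset X_j$ of measure at most $\eta_j$ such that $\cE(f)\ge c_0\|f\|^2$ for every $f$ vanishing on $F\times\Xi$.
\end{lemma}

\begin{proof}
Choose $\epsilon\in(0,1/4]$, depending only on $m$, such that $\sum_{i\le2\epsilon v}\binom{2mv}{i}\le2^{v/4}$ for all $v$. Call a connected subgraph with $v$ vertices \emph{dense} if it has at least $(m-\epsilon)v$ edges. It is then multicyclic, so $v\ge b(j)$. At most $2\epsilon v$ of its half-edges are missing, so there are at most $N2^{v/4}$ dense subgraphs with $v$ vertices. By \eqref{flat}, each is flat with probability at most $|\Sigma|2^{-3v/4}$.

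Let $F$ be the vertex set of a maximal family of vertex-disjoint flat dense subgraphs. For disjoint subgraphs, the events of being flat are independent. Summing over all disjoint families gives
$$\bE_\varphi2^{|F|/4}\le\prod_{H\text{ dense}}\Bigl(1+2^{v(H)/4}\,\bP_\varphi(H\text{ is flat})\Bigr)\le\exp\bigl(7|\Sigma|N2^{-b(j)/4}\bigr).$$
By Markov's inequality, $|F|\le\eta_jN$ with the stated probability.

Let $\sigma:Z_j\to\{0\}\cup\mu_p$ vanish on $F\times\Xi$, and let $U=\{x:\sigma(x,\cdot)\ne0\}$. Consider the graph on $U$ formed by the edges along which the labels $\sigma(x,\cdot)$ are compatible. Its components are flat and avoid $F$, so none of them is dense. Hence at least $\epsilon|U|$ of the $m|U|$ edges starting in $U$ do not belong to this graph. It follows that
\begin{equation}
\label{frustration}
\sum_{i=1}^m\#\{z:(T_i\sigma)(z)\ne\sigma(z)\}\ge\frac{\epsilon}{|\Xi|}\,\#\{z:\sigma(z)\ne0\}.
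\end{equation}

We pass to general $f$ by the rounding used in Cheeger inequalities for signed graphs \cite{Trevisan,LLPP}. For $t>0$ and a uniform angle $\theta$, round a complex number $a$ to $0$ if $|a|^2\le t$, and otherwise to the element of $\mu_p$ nearest to $e^{\sqrt{-1}\theta}a/|a|$. For almost every $\theta$, rounding the values of $f$ commutes with each $T_i$.

The probability that $a$ and $a'$ are rounded differently, integrated over $t>0$, is at most
$$\bigl||a|^2-|a'|^2\bigr|+\frac p{2\pi}\min(|a|,|a'|)^2\,\angle(a,a')\le p\,|a-a'|\,(|a|+|a'|).$$
Apply \eqref{frustration} to the rounding of $f$, and integrate over $t$ and $\theta$. By the Cauchy--Schwarz inequality,
$$\frac\epsilon{|\Xi|}\|f\|^2\le2p\,\|f\|\sum_i\|T_if-f\|\le4pm\,\|f\|\,\cE(f)^{1/2}.$$
So we may take $c_0=\bigl(\epsilon/(4pm|\Xi|)\bigr)^2$.
\end{proof}

For $\theta>0$, let $\kappa_j(\theta)$ be the infimum of $\langle\Delta u,u\rangle/\|u\|^2$ over the nonzero $u\in L^2(X_j)$ whose support has measure at most $\theta$. If there is no such $u$, put $\kappa_j(\theta)=1$. The following lemma is deterministic. Its point is that the coefficient of $\kappa_j$ tends to $1$ as $\eta\to0$.

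\begin{lemma}
\label{truncation}
There is a constant $C_1$ with the following property. Let $0<\eta\le1$, and suppose that $\cE(f)\ge c_0\|f\|^2$ for all $f$ vanishing on a set $F'\subset Z_j$ of measure at most $\eta$. Then
$$\lambda(\varphi)\ge\min\Bigl\{\frac{c_0}8,\ \frac{\kappa_j(C_1\sqrt\eta)}{1+C_1\eta^{1/6}}\Bigr\}.$$
\end{lemma}

\begin{proof}
Suppose that $\lambda=\lambda(\varphi)\le c_0/8$, and let $f$ be a corresponding eigenfunction. For $a>0$, let $\pi_a$ be the nearest-point projection of $\mathbb C$ onto the closed disc of radius $a$ about $0$. Put
$$f_a=\pi_a\circ f,\qquad f^a=f-f_a,\qquad I(a)=\int(|f|-a)_+ ,$$
and let $\nu(a)$ be the measure of $\{|f|>a\}$.

Both $P=\pi_a$ and $P=\mathrm{id}-\pi_a$ commute with rotations and satisfy
$$|Pz-Pz'|^2\le\operatorname{Re}\bigl((z-z')\overline{(Pz-Pz')}\bigr).$$
Pairing the eigenvalue equation with $f_a$ and with $f^a$ therefore gives
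\begin{equation}
\label{energies}
\cE(f_a)\le\lambda\bigl(\|f_a\|^2+aI(a)\bigr),\qquad \cE(f^a)\le\lambda\bigl(\|f^a\|^2+aI(a)\bigr).
\end{equation}
Apply the hypothesis to $f_a-f_a1_{F'}$. Since $\cE(f_a1_{F'})\le\|f_a1_{F'}\|^2\le a^2\eta$, we obtain
$$c_0\bigl(\|f_a\|^2-a^2\eta\bigr)\le2\lambda\bigl(\|f_a\|^2+aI(a)\bigr)+2a^2\eta .$$
As $\|f_a\|^2\ge a^2\nu(a)$, this implies
\begin{equation}
\label{distribution}
\nu(a)\le\frac{I(a)}{2a}+B\eta,\qquad\text{where }B=6/c_0 .
\end{equation}

The function $I$ is piecewise linear, with derivative $-\nu$. By \eqref{distribution}, the derivative of $a^{1/2}I(a)$ is at least $-B\eta a^{1/2}$. Choose $a_1>0$ with $I(a_1)=\eta a_1$, and put $a=\eta^{1/3}a_1$. Integrating from $a$ to $a_1$ gives $a^{1/2}I(a)\le2B\eta a_1^{3/2}$. Using \eqref{distribution} again, we get
$$aI(a)\le2B\eta^{7/6}a_1^2,\qquad \nu(a)\le2B\sqrt\eta,\qquad \nu(a_1)\le2B\eta .$$
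By the Cauchy--Schwarz inequality,
$$\|f^a\|^2\ge\|f^{a_1}\|^2\ge\frac{I(a_1)^2}{\nu(a_1)}\ge\frac{\eta a_1^2}{2B}.$$
So \eqref{energies} yields $\cE(f^a)\le\lambda(1+4B^2\eta^{1/6})\|f^a\|^2$.

Finally, let $u(x)$ be the norm of $f^a(x,\cdot)$ in $L^2(\Xi)$. Then $\|u\|=\|f^a\|>0$, and the support of $u$ has measure at most $2B|\Xi|\sqrt\eta$. The triangle inequality gives $\langle\Delta u,u\rangle\le\cE(f^a)$. The lemma follows with $C_1=4B^2|\Xi|$.
\end{proof}

We can now combine the lemmas.

\begin{proof}[Proof of Theorem~\ref{main}]
If $\eta_j\le1$, let $\beta=\beta_k$ be the lower bound of Lemma~\ref{truncation} for $\eta=\eta_j$. Otherwise put $\beta=0$. This number depends only on $\cX_j$, and $\beta\le1/8$. We claim that there is a constant $C_2$ such that, almost surely,
\begin{equation}
\label{step}
\delta_k\ge(1-C_2k^{-1/2})\,\beta_k\quad\text{for all large }k .
\end{equation}
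We may assume that $\beta>0$. Resample at level $k$, and take $n=\lfloor N^{3/4}/(2\beta)\rfloor$. Then $(1-\beta)^n\ge\exp(-N^{3/4})$. Lemmas~\ref{local gap} and~\ref{truncation} therefore give
$$\bE_\varphi(1-\lambda(\varphi))^n\le2(1-\beta)^n .$$
By Lemma~\ref{trace} and Markov's inequality, with probability at least $1-k^{-2}$ we have
$$1-\delta_k\le(1-\beta)\bigl(2k^2p^{dk}\bigr)^{1/n}.$$
Since $n\ge N^{3/4}/(4\beta)$ and $N\ge k^2/(dp)^2$, the last factor is $1+O(\beta k^{-1/2})$. The Borel--Cantelli lemma now gives \eqref{step}.

Fix $\bg$ for which \eqref{step} and the almost sure conclusions of Lemma~\ref{girth} and Corollary~\ref{positive} hold. From here on, constants may depend on $\bg$. Choose $l_0$ such that $\delta_l>0$ for all $l>l_0$.

Suppose that $j>l_0$ and that the support of $u\in L^2(X_j)$ has measure at most $\theta$. By the Cauchy--Schwarz inequality on each fiber over $X_{l_0}$, the projection of $u$ to $L^2(X_{l_0})$ has squared norm at most $p^{dl_0}\theta\|u\|^2$. Hence
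$$\kappa_j(\theta)\ge(1-p^{dl_0}\theta)\min_{l_0<l\le j}\delta_l .$$
Inserting this in \eqref{step}, we find $C_3$ and $k_*\ge6$ such that, for all $k\ge k_*$, we have $j(k)>l_0$ and
\begin{equation}
\label{recursion}
\delta_k\ge(1-\epsilon_k)\min\Bigl\{\frac{c_0}8,\ \min_{l_0<l\le j(k)}\delta_l\Bigr\},
\end{equation}
where
$$\epsilon_k=C_3\bigl(k^{-1/12}+2^{-b(j(k))/24}\bigr).$$
Enlarge $k_*$ so that, for $k\ge k_*$, we have $\epsilon_k\le1/2$ and $j(k)\le\lfloor k/3\rfloor$, and the inequality of Lemma~\ref{girth} holds at $\lfloor k/3\rfloor$.

Start from any $k\ge k_*$, pass to an index $l$ attaining the inner minimum in \eqref{recursion}, and repeat until the index falls below $k_*$. This gives integers $k_*\le k_0<\dots<k_T=k$ with $k_{t-1}\le j(k_t)$ and
\begin{equation}
\label{product}
\delta_k\ge\prod_{t=0}^T(1-\epsilon_{k_t})\cdot\min\Bigl\{\frac{c_0}8,\ \min_{l_0<l<k_*}\delta_l\Bigr\}.
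\end{equation}
We have $k_t\ge2^tk_*$. We also have $b(k_t)\ge t/2$. This is clear for $t\le2$. For $t>2$, put $k'=\lfloor k_t/3\rfloor$. Then $k'\ge2^t$ and $k'\ge k_{t-1}$, so $j(k')\ge k_{t-2}$. By Lemma~\ref{girth} and induction,
$$b(k_t)\ge b(3k')\ge\min\{t,\ b(k_{t-2})+1\}\ge t/2 .$$
Since $b(j(k_t))\ge b(k_{t-1})$ for $t\ge1$, it follows that
$$\epsilon_{k_t}\le C_3\bigl(2^{-t/12}+2^{-(t-1)/48}\bigr).$$
These bounds are summable, and each $\epsilon_{k_t}$ is at most $1/2$. So the right side of \eqref{product} has a positive lower bound independent of $k$.
\end{proof}

\section{Further extensions}
\label{further}

The graphs $\cX_k$ are disconnected with positive probability, for example when all the $g_i$ act trivially on $X_2$. The next result shows that the connected case also has positive probability.

\begin{theorem}
\label{connected}
For every $m\ge2$, the probability that all the graphs $\cX_k$ are connected and form a family of expanders is positive. It tends to $1$ as $m\to\infty$.
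\end{theorem}

\begin{proof}
Suppose that $\cX_{k-1}$ is connected. Then so is $\cX_{j(k)}$. By \eqref{split}, the conditional probability that $\cX_k$ is disconnected is at most $p^{dk}|\Sigma|2^{-N(k)}$. This bound is summable and does not depend on $m$. Given $\epsilon\in(0,1)$, choose $k_0\ge dp$ such that its sum over $k>k_0$ is less than $\epsilon$. Then
$$\bP(\text{all the }\cX_k\text{ are connected})\ge(1-\epsilon)\,\bP(\cX_{k_0}\text{ is connected}).$$
The last probability is positive, because translation by $(1,0,\dots,0)$ and a cyclic permutation of the coordinates generate a transitive group. It tends to $1$ as $m\to\infty$, because $G_{k_0}$ is finite and transitive. Now apply Theorem~\ref{main}.
\end{proof}

We finish with the analogue in characteristic $p$. Let $q$ be a power of $p$, and define $\cG$, $\cX_k$ and $\delta_k$ with $\bF_q[[t]]$ in place of $\bZ_p$. Fact~\ref{flow} is no longer available, so we assume the conclusion that it was used to prove.

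\begin{theorem}
\label{function field}
Let $d,m\ge2$. For almost every tuple $\bg\in\cG^m$ whose Schreier graphs on $(\bF_q[t]/(t^k))^d$ have a bounded number of components, these components form a family of expanders. The tuples for which all the graphs are connected form a set of positive measure.
\end{theorem}

\begin{proof}
Put $V=\bF_q^d$ and $j=\lfloor\log_q(k/d)\rfloor$. We first check Lemma~\ref{interpolation}. Let $A$ be the set of polynomials in $\bF_q[t]$ of degree less than $j$. For $a_0\in A$ put
$$P_{a_0}(x)=\prod_{a\in A\setminus\{a_0\}}(x-a),\qquad e=\sum_{a\in A\setminus\{0\}}\operatorname{ord}_t(a)<q^j .$$
If $x\equiv a_0\pmod{t^j}$, then $t^{-e}P_{a_0}(x)$ is a unit whose residue does not depend on $x$. For every other $x\in\bF_q[[t]]$,
$$\operatorname{ord}_tP_{a_0}(x)\ge e+j-\operatorname{ord}_t(x-a_0)>e .$$
Since $de\le k-1$, the polynomials $t^{k-1-de}\prod_{i=1}^dP_{a_i}(x_i)$ have integral coefficients. Their linear combinations with coefficients in $V$ give the required maps $h_\varphi$.

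Apart from Lemma~\ref{orbits}, the arguments of Section~\ref{proofs} use only \eqref{taylor}, Lemma~\ref{interpolation}, and the fact that the characters of $V$ take values in $\mu_p$. They apply with $t$ in place of $p$ in congruences and $q$ in place of $p$ in cardinalities. Lemma~\ref{orbits} served only to show that $\delta_k>0$ for large $k$, and this is now our hypothesis. This proves the first assertion.

For the second, the proof of Theorem~\ref{connected} applies once we have a pair that is transitive at every level. Identify $\bF_q[[t]]^d$ with $\bF_{q^d}[[t]]$, and let $\zeta$ generate $\bF_{q^d}^\times$. Take translation by $1$ and multiplication by $u=\zeta(1+t)$. The group they generate contains the translations by all elements of $\bF_p[u]$. This ring is dense in $\bF_{q^d}[[t]]$, since its closure contains $\zeta=\lim_nu^{q^{dn}}$ and hence also $t$.
\end{proof}

\end{document}
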